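\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Hyp}{\mathbb H}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title[Kwapie\'n's theorem and Hadamard expanders]{Kwapie\'n's theorem fails for Hadamard spaces,\\ and an entropy threshold for Hadamard expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Hadamard space that embeds with distortion $\sqrt3$ into an Alexandrov space of nonnegative curvature but has no coarse embedding into Hilbert space. We also construct a counterexample with the two curvature signs exchanged, and one that embeds isometrically into spaces of both signs. Furthermore, we show that subsets of nonnegatively curved spaces are isometrically closed under all metric transforms. These results answer four questions of Eskenazis, Mendel and Naor.

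We then turn to expanders with respect to all Hadamard spaces. We do not decide whether they exist, but we prove a dichotomy: a Poincar\'e inequality for block dynamics that beats the entropy bound by any factor $1+\e$ can be amplified to such expanders. Consequently, either Hadamard expanders exist, or the square root of the entropy metric of every finite family of random variables embeds into a Hadamard space with distortion $2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counterexamples to convex Kwapie\'n formulations}

We begin with our first main result.

\begin{theorem}\label{thm:hadamard}
There is a separable Hadamard space $X$ that embeds with distortion at most $\sqrt3$ into an Alexandrov space of nonnegative curvature, yet does not embed coarsely into Hilbert space, even on average.
\end{theorem}

The terminology is as follows. A geodesic metric space is $\mathrm{CAT}(0)$ if every point $z$ and every constant speed geodesic $\sigma:[0,1]\to X$ satisfy
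\begin{equation}\label{eq:cn}
d(z,\sigma(t))^2\le (1-t)\,d(z,\sigma(0))^2+t\,d(z,\sigma(1))^2-t(1-t)\,d(\sigma(0),\sigma(1))^2\qquad(0\le t\le 1).
\end{equation}
A \emph{Hadamard space} is a complete $\mathrm{CAT}(0)$ space. A geodesic space has \emph{nonnegative curvature} if the reverse of \eqref{eq:cn} always holds. A map has \emph{distortion} at most $D$ if, after rescaling, it multiplies every distance by a factor in $[1,D]$. All of our nonembeddability statements come from the following property.

\begin{definition}\label{def:conc}
A metric space $X$ \emph{concentrates in Hilbert space} if it carries compactly supported Borel probability measures $\mu_n$ such that:
\begin{enumerate}
\item $(\mu_n\times\mu_n)\{(x,y): d(x,y)\le R\}\to0$ for every $R>0$.
\item For every nondecreasing $\Omega:[0,\infty)\to[0,\infty)$, the integrals $\iint\|F(x)-F(y)\|\,d\mu_n\,d\mu_n$ are bounded uniformly over all $n$ and all Borel maps $F:\supp\mu_n\to\ell_2$ with $\|F(x)-F(y)\|\le\Omega(d(x,y))$.
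\end{enumerate}
\end{definition}

Such a space has no coarse embedding on average into Hilbert space in the sense of \cite{EMN25}. It has no coarse embedding either, because on $\supp\mu_n$ one could replace that embedding by a map that is constant on the cells of a finite Borel partition into sets of diameter at most $1$.

Kwapie\'n \cite{Kwa} proved that a Banach space of type $2$ and cotype $2$ is isomorphic to a Hilbert space. Nonnegative curvature implies a metric form of type $2$, and nonpositive curvature implies a metric form of cotype $2$. By a classical theorem of Wilson and Blumenthal, a geodesic space with both curvature signs is a convex subset of a Hilbert space.

Answering a question of Ding, Lee and Peres \cite{DLP}, Eskenazis, Mendel and Naor \cite{EMN25} found a metric space that embeds bi-Lipschitzly into spaces of both signs but not coarsely into Hilbert space. Their example is a snowflake, so it contains no nonconstant rectifiable curve. They asked whether there is a geodesic example. They also asked for a geodesic counterexample that has sharp metric cotype $2$ and Enflo type $2$. Theorem~\ref{thm:hadamard} answers both questions with a space that is itself nonpositively curved, and hence has unique geodesics and barycenters.

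\begin{corollary}
The space $X$ of Theorem~\ref{thm:hadamard} has Enflo type $2$, Markov type $2$ and sharp metric cotype $2$, and it is Markov $2$-convex. Every $L$-Lipschitz map from a subset of $X$ to a Hadamard space, in particular to $X$ itself, extends to a $\sqrt3L$-Lipschitz map on $X$.
\end{corollary}

Indeed, all Hadamard spaces have Enflo type $2$ and sharp metric cotype $2$; see \cite{EMN19}. Nonnegatively curved spaces have Markov type $2$ \cite{Oht} and are Markov $2$-convex \cite{AN}. Lipschitz maps from their subsets to Hadamard spaces extend with no loss \cite{LS}.

The two signs can be exchanged, and the example is then an abelian group with an invariant metric.

\begin{theorem}\label{thm:torus}
There is a discrete subgroup $\Lambda\subset\ell_2$ such that the nonnegatively curved space $\ell_2/\Lambda$ embeds bi-Lipschitzly into a Hadamard space and concentrates in Hilbert space.
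\end{theorem}

Both proofs use the method of Gromov \cite{Gro} and Kondo \cite{Kon}, which is to take the cone over a space without short closed geodesics. They used graphs of large girth. Cones over such graphs contain large binary trees with bounded distortion, which is incompatible with nonnegative curvature. For Theorem~\ref{thm:hadamard} we replace the graph by an infinite dimensional hyperbolic manifold, using the embedding of trees of Burger, Iozzi and Monod \cite{BIM}. Theorem~\ref{thm:torus} uses the flat tori of Khot and Naor \cite{KN}.

\begin{question}
Does Theorem~\ref{thm:hadamard} hold with $1+\e$ in place of $\sqrt3$, for every $\e>0$?
\end{question}

\subsection{Isometric rigidity under metric transforms}

A \emph{metric transform} is a concave nondecreasing function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$. It was shown in \cite{EMN25} that $(Y,\varphi\circ d)$ embeds with distortion less than $4$ into a $\mathrm{CAT}(0)$ space whenever $Y$ is $\mathrm{CAT}(0)$. That paper asks whether nonnegative curvature has a similar property. It does, and with no distortion.

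\begin{theorem}\label{thm:transform}
\begin{enumerate}
\item If $Y$ has nonnegative curvature and $\varphi$ is a metric transform, then $(Y,\varphi\circ d)$ embeds isometrically into a space of nonnegative curvature.
\item If $Y$ is a Hadamard space and $0<\theta<1$, then $(Y,d^\theta)$ embeds isometrically into a Hadamard space.
\end{enumerate}
\end{theorem}

The second part is an analogue of Schoenberg's theorem on snowflakes of Hilbert space \cite{Sch}. It answers negatively the question in \cite{EMN25} about an isometric version of Kwapie\'n's theorem.

\begin{corollary}\label{cor:isometric}
For every Hadamard space $Y$, the space $(Y,\sqrt d)$ embeds isometrically both into a Hadamard space and into a space of nonnegative curvature. In particular, there is a separable metric space that has both isometric embeddings and concentrates in Hilbert space.
\end{corollary}

\subsection{Hadamard expanders and entropy}

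Graphs may have loops and multiple edges. For a regular graph $G=(V,E)$, let $\gamma(G)$ be the least constant such that every Hadamard space $Y$ and every $f:V\to Y$ satisfy
\[
\E_{u,v\in V}\, d(f(u),f(v))^2\le\gamma(G)\,\E_{(u,v)\in E}\,d(f(u),f(v))^2 .
\]
A \emph{Hadamard expander} is a sequence of $3$-regular graphs $G_n$ with $|V(G_n)|\to\infty$ and $\sup_n\gamma(G_n)<\infty$. Whether one exists is a well-known open problem \cite{MN15,EMN19,EMN25}. Our second main result reduces it, in one direction, to an embedding problem for Shannon entropy $H$. We do not know which of the two alternatives below holds.

\begin{theorem}\label{thm:dichotomy}
There is a universal constant $c>0$ for which exactly one of the following is true.
\begin{enumerate}
\item[(I)] A Hadamard expander exists.
\item[(II)] Every $d$-regular graph $G$ with $N\ge2$ vertices and $d\ge2$ satisfies $\gamma(G)\ge c\log N/\log d$. Moreover, for any finitely valued random variables $Z_1,\dots,Z_k$ there are points $p_1,\dots,p_k$ of a Hadamard space such that, for all $i,j$,
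\begin{equation}\label{eq:entropy}
\max\big\{H(Z_i|Z_j),H(Z_j|Z_i)\big\}\le d(p_i,p_j)^2\le\Big(\sqrt{H(Z_i|Z_j)}+\sqrt{H(Z_j|Z_i)}\Big)^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The \emph{entropy metric} is $H(Z_i|Z_j)+H(Z_j|Z_i)$. By \eqref{eq:entropy}, alternative (II) embeds its square root with distortion at most $2$. Thus a single finite family of random variables that requires larger distortion would produce a Hadamard expander. No bound on degrees, no spectral gap and no asymptotic estimate would be needed.

The first assertion of (II) follows quickly from the zigzag machinery of Mendel and Naor \cite{MN13,MN14,MN15}. That machinery needs a starting graph that beats $\log N/\log d$ by a large constant factor. The new step is Proposition~\ref{prop:amplify}, which shows that for block dynamics any factor greater than $1$ suffices. It is the exact constant $1$ that allows us to deduce \eqref{eq:entropy}. Amplification of a small gap by recursive composition has a precedent in network coding \cite{BKL,BGS}. The other ingredients from information theory are type classes, used as in \cite{CY}, and random binning \cite{SW}.

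\begin{question}
Does the square root of the entropy metric of every finite family of random variables embed into a Hadamard space with distortion at most $2$?
\end{question}

When the $Z_i$ are linear functions of a uniformly random vector over a finite field, the answer is positive, by the $\mathrm{CAT}(0)$ geometry of modular lattices; see \cite[\S2.2]{HH}.

\section{Alexandrov spaces, quotients and cones}

We use the following characterization \cite{LS,Stu99}. A geodesic space has nonnegative curvature if and only if
\begin{equation}\label{eq:lss}
\sum_{i,j}\lambda_i\lambda_j\,d(x_i,x_j)^2\le2\sum_i\lambda_i\,d(x_i,z)^2
\end{equation}
for all points $z,x_1,\dots,x_k$ and all probability vectors $\lambda$. Each of the two curvature conditions is preserved by rescaling and by pointed $\ell_2$ products.

For a set $S$, let $\mathcal P_+(S)$ consist of the functions $(x,y)\mapsto d(f(x),f(y))^2$, where $f$ maps $S$ to a space of nonnegative curvature. Define $\mathcal P_-(S)$ in the same way with Hadamard targets. If a group $\Gamma$ acts on $Y$ by isometries, write $d_\Gamma(x,y)=\inf_{g\in\Gamma}d(x,gy)$, and let $Y/\Gamma$ be the associated metric space. The next two lemmas are standard.

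\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item $\mathcal P_\pm(S)$ are convex cones. A function belongs to $\mathcal P_\pm(S)$ if its restriction to each finite $T\subset S$ is a limit of elements of $\mathcal P_\pm(T)$.
\item If $Y$ has nonnegative curvature, then $d_\Gamma^2\in\mathcal P_+(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling and $\ell_2$ products show that $\mathcal P_\pm(S)$ are convex cones. For the second assertion of (1), take an ultralimit of the approximating maps along the directed set of pairs consisting of a finite subset and a precision. Ultralimits preserve being geodesic, inequality \eqref{eq:lss}, and the $\mathrm{CAT}(0)$ condition \cite[II.3.10]{BH}.

For (2), translate each $x_i$ so that it almost realizes its $d_\Gamma$-distance to $z$. Then \eqref{eq:lss} in $Y$ gives \eqref{eq:lss} in $Y/\Gamma$. The quotient is a length space, so its ultrapower is geodesic, and the ultrapower still satisfies \eqref{eq:lss}.
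\end{proof}

The Euclidean cone $\cone(M)$ over a metric space $M$ is $[0,\infty)\times M$, with $\{0\}\times M$ collapsed to a point, and with
\[
d\big((s,x),(t,y)\big)^2=(s-t)^2+2st\big(1-\cos\min\{d(x,y),\pi\}\big).
\]
By Berestovski\u\i's theorem, $\cone(M)$ is $\mathrm{CAT}(0)$ if and only if $M$ is $\mathrm{CAT}(1)$ \cite[II.3.14]{BH}. It is complete if $M$ is complete.

\begin{lemma}\label{lem:cone}
Let $\Gamma$ act by isometries on a Hadamard space $Y$, with $d(y,gy)\ge2\pi$ for all $y\in Y$ and $g\ne1$. Then $\cone(Y/\Gamma)$ is a Hadamard space.
\end{lemma}

\begin{proof}
The projection onto $M=Y/\Gamma$ is a locally isometric covering, and $M$ is complete. An orbit has at most one point at distance less than $\pi$ from a given point. Hence distances less than $\pi$ in $M$ are attained by lifts and realized by geodesics.

A geodesic triangle in $M$ of perimeter less than $2\pi$ lifts to a closed path, by the assumption on displacements. The lifted sides are geodesics of the same lengths, since the projection is $1$-Lipschitz. The lifted triangle satisfies the $\mathrm{CAT}(1)$ comparison because $Y$ is $\mathrm{CAT}(0)$. Projecting does not increase distances, so the original triangle satisfies it too.
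\end{proof}

\section{Counterexamples to convex Kwapie\'n formulations}

\subsection{Cones over hyperbolic manifolds}

Let $\Hyp=\{(x_0,x')\in\R\times\ell_2:\ x_0=\sqrt{1+\|x'\|^2}\}$, with the metric given by $\cosh d(x,y)=x_0y_0-\langle x',y'\rangle$. This is the separable infinite dimensional real hyperbolic space. It is a Hadamard space.

\begin{proposition}\label{prop:hyp}
For every group $\Gamma$ acting isometrically on $\Hyp$, there is a map $\iota$ from $\cone(\Hyp/\Gamma)$ to a space of nonnegative curvature such that $d(\iota a,\iota b)\le d(a,b)\le\sqrt3\,d(\iota a,\iota b)$ for all $a,b$.
\end{proposition}

\begin{proof}
Put $\Phi(x)=\bigoplus_{j\ge0}x_0^{-j-1}(x')^{\otimes j}$. Summing a geometric series gives
\[
\langle\Phi(x),\Phi(y)\rangle=\frac1{x_0y_0-\langle x',y'\rangle}=\sech d(x,y).
\]
Let $\mathcal K$ be the closed span of $\Phi(\Hyp)$. The kernel above is $\Gamma$-invariant, so $g\Phi(x)=\Phi(gx)$ defines an orthogonal action of $\Gamma$ on $\mathcal K$.

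Define $\iota(s,\Gamma x)=\Gamma\cdot s\Phi(x)\in\mathcal K/\Gamma$. By Lemma~\ref{lem:closure}, $\mathcal K/\Gamma$ is a subset of a space of nonnegative curvature. Writing $u=d_\Gamma(x,y)$, we have
\[
d\big(\iota(s,\Gamma x),\iota(t,\Gamma y)\big)^2=(s-t)^2+2st(1-\sech u).
\]
It therefore suffices to show that, for all $u\ge0$,
\begin{equation}\label{eq:sech}
1-\sech u\le1-\cos\min\{u,\pi\}\le3(1-\sech u).
\end{equation}
The first inequality is clear for $u\ge\pi/2$. For $u<\pi/2$ it says that $\cos u\cosh u\le1$, which holds because the logarithmic derivative $\tanh u-\tan u$ is nonpositive. For the second inequality, $\cosh u\ge1+u^2/2$ gives
\[
3(1-\sech u)\ge\frac{3u^2}{2+u^2}\ge\min\Big\{\frac{u^2}2,2\Big\}\ge1-\cos\min\{u,\pi\}.\qedhere
\]
\end{proof}

We need the following theorem of Burger, Iozzi and Monod \cite[Theorem~A]{BIM}. Let $T$ be a countably infinite tree and let $\lambda>1$. Then $\operatorname{Aut}(T)$ has an isometric action on $\Hyp$, and there is an equivariant map $\Psi$ from the vertices of $T$ to $\Hyp$, such that
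\begin{equation}\label{eq:bim}
\cosh d(\Psi u,\Psi v)=\lambda^{d_T(u,v)}.
\end{equation}

\begin{lemma}\label{lem:graph}
Let $G$ be a finite connected simple graph of finite girth $\ell$. There is a group $\Gamma$ acting on $\Hyp$ such that $X_G=\cone(\Hyp/\Gamma)$ is a Hadamard space containing points $(q_v)_{v\in V(G)}$ with
\[
\min\{d_G(u,v),\ell\}\le d(q_u,q_v)^2\le12\pi\min\{d_G(u,v),\ell\}.
\]
\end{lemma}

\begin{proof}
Let $T$ be the universal covering tree of $G$, let $\Gamma$ be the deck group, and take $\lambda=e^{2\pi/\ell}$ in \eqref{eq:bim}. Each $g\in\Gamma\setminus\{1\}$ translates an axis in $T$ by at least $\ell$. So $d_T(v,g^jv)\ge j\ell$ for every vertex $v$ and every $j\ge1$. Since $e^t\ge\cosh t$, we get $d(\Psi v,g^j\Psi v)\ge2\pi j$. Hence every $x\in\Hyp$ satisfies
\[
j\,d(x,gx)\ge d(x,g^jx)\ge2\pi j-2d(x,\Psi v).
\]
Letting $j\to\infty$ gives $d(x,gx)\ge2\pi$. Thus $X_G$ is a Hadamard space by Lemma~\ref{lem:cone}.

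Put $q_v=(\sqrt\ell,\Gamma\Psi\tilde v)$, where $\tilde v\in T$ is any lift of $v$. By \eqref{eq:bim}, $\sech d_\Gamma(\Psi\tilde u,\Psi\tilde v)=e^{-2\pi r/\ell}$, where $r=d_G(u,v)$. So \eqref{eq:sech} gives
\[
2\ell\big(1-e^{-2\pi r/\ell}\big)\le d(q_u,q_v)^2\le6\ell\big(1-e^{-2\pi r/\ell}\big).
\]
The right side is at most $\min\{12\pi r,6\ell\}$. By concavity, the left side is at least $2(1-e^{-2\pi})\min\{r,\ell\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hadamard}]
Let $G_n$ be classical expanders of a fixed degree whose girths tend to infinity \cite{LPS}. Let $X$ be the $\ell_2$ product of the cones $X_{G_n}$, pointed at their apexes. It is a separable Hadamard space. Applying Proposition~\ref{prop:hyp} in each coordinate embeds $X$ with distortion at most $\sqrt3$ into a space of nonnegative curvature.

Let $\mu_n$ be uniform on the points $q_v$ of the $n$th factor. The degrees are bounded and the girths tend to infinity, so Lemma~\ref{lem:graph} gives condition (1) of Definition~\ref{def:conc}. Adjacent vertices are mapped to points at distance at most $\sqrt{12\pi}$. Hence, if $\delta>0$ is a lower bound for the spectral gaps, every $F$ as in condition (2) satisfies
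\[
\E_{u,v}\|F(q_u)-F(q_v)\|^2\le\delta^{-1}\,\Omega\big(\sqrt{12\pi}\big)^2 .
\]
So $X$ concentrates in Hilbert space.
\end{proof}

\subsection{Flat tori}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
By the Conway--Thompson theorem \cite[II.9.5]{MH}, there are $c_0>0$ and self-dual lattices $\Lambda_n\subset\R^n$ whose shortest nonzero vectors have length $\ell_n\ge c_0\sqrt n$. By Banaszczyk's transference theorem \cite{Ban}, the covering radius of an $n$-dimensional lattice times the minimal length in its dual is at most $n/2$. So the torus $T_n=\R^n/\Lambda_n$ has diameter at most $n/(2\ell_n)\le\ell_n/(2c_0^2)$.

Let $\Lambda=\bigoplus_n\Lambda_n\subset\ell_2$. Then $\ell_2/\Lambda$ is the pointed $\ell_2$ product of the $T_n$, so it has nonnegative curvature.

By Lemma~\ref{lem:cone}, the cone over $(T_n,2\pi d/\ell_n)$ is a Hadamard space. The map $x\mapsto(\ell_n/2\pi,x)$ sends points at distance $r$ to points at distance
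\[
\frac{\ell_n}\pi\sin\min\Big\{\frac{\pi r}{\ell_n},\frac\pi2\Big\}\in\Big[\frac2\pi\min\Big\{r,\frac{\ell_n}2\Big\},\,r\Big].
\]
By the diameter bound, these maps are bi-Lipschitz uniformly in $n$. Their product is the required embedding.

For concentration we follow the Fourier argument of \cite{KN}. Let $\mu_n$ be the Haar probability measure on $T_n$. A ball of radius $R\le\ell_n/2$ has measure at most $(2R/\ell_n)^n$, which gives condition (1) of Definition~\ref{def:conc}. Let $F$ be as in condition (2), let $x,y\sim\mu_n$ be independent, and let $\xi$ be an independent centered Gaussian vector with covariance $I/n$. Parseval's identity and self-duality give
\[
\E\|F(x+\xi)-F(x)\|^2=2\sum_{k\in\Lambda_n}\|\widehat F(k)\|^2\big(1-e^{-2\pi^2|k|^2/n}\big)\ge\big(1-e^{-2\pi^2c_0^2}\big)\,\E\|F(x)-F(y)\|^2 .
\]
Cutting the segment from $x$ to $x+\xi$ into pieces of length at most $1$ bounds the left side by $\Omega(1)^2\,\E(1+|\xi|)^2\le4\Omega(1)^2$.
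\end{proof}

\section{Isometric rigidity under metric transforms}

To truncate a metric, we let a particle disappear into a reservoir and reappear elsewhere. The reservoir is in the spirit of the transportation distance of Figalli and Gigli \cite{FG}. Moving mass cheaply along a fine chain is the mechanism of \cite{ANN}.

\begin{lemma}\label{lem:trunc}
If $Y$ has nonnegative curvature and $\tau>0$, then $\min\{d^2,\tau\}\in\mathcal P_+(Y)$.
\end{lemma}

\begin{proof}
Fix a finite set $S\subset Y$ and an integer $N\ge1$. Join each pair of points of $S$ by a geodesic and divide it into $N$ equal parts. Let $P\supseteq S$ be the set of all division points.

Let $W$ be the $\ell_2$ product of copies of $Y\times\R$ indexed by $\{*\}\cup P$. It has nonnegative curvature, and the group $\Gamma$ of permutations of the index set acts on it isometrically. Put $h=\sqrt{\tau/2}$, and for $x\in S$ define
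\[
\hat x=\big((x,h),\,(p,0)_{p\in P}\big)\in W.
\]

Let $x,y\in S$ be distinct. A permutation that fixes $*$ has squared cost at least $d(x,y)^2$, with equality for the identity. Any other permutation changes the heights of two particles by $h$, so its squared cost is at least $2h^2=\tau$.

Let $x=p_0,\dots,p_N=y$ be the division points between $x$ and $y$. Match $(x,h)$ to $(p_0,0)$, each $(p_{i-1},0)$ to $(p_i,0)$, and $(p_N,0)$ to $(y,h)$, and leave the other particles in place. This has squared cost $\tau+d(x,y)^2/N$. Thus $d_\Gamma(\hat x,\hat y)^2\to\min\{d(x,y)^2,\tau\}$ as $N\to\infty$, and Lemma~\ref{lem:closure} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transform}]
(1) The function $\omega(t)=\varphi(\sqrt t)^2$ is again a metric transform \cite[Remark~5.4]{MN04}. On a finite subset of $Y$, the function $d^2$ takes finitely many positive values $t_i$. The piecewise linear interpolation of $\omega$ at $0$ and at these values is concave and nondecreasing. It is therefore a nonnegative combination of the functions $\min\{t,t_i\}$. Now apply Lemmas~\ref{lem:trunc} and~\ref{lem:closure}.

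(2) Put $\kappa(u)=2-2\cos\min\{u,\pi\}$. For $\tau>0$, the map $y\mapsto(1,y)$ into the Hadamard space $\cone(Y,\tau d)$ shows that $\kappa(\tau d)\in\mathcal P_-(Y)$. These are the cones used in \cite{EMN25}. We integrate over them as in \cite{Sch}:
\[
\int_0^\infty\kappa(\tau d)\,\frac{d\tau}{\tau^{1+2\theta}}=d^{2\theta}\int_0^\infty\kappa(u)\,\frac{du}{u^{1+2\theta}} .
\]
The last integral is finite and positive. On a finite subset of $Y$, the left side is a limit of Riemann sums. So $d^{2\theta}\in\mathcal P_-(Y)$ by Lemma~\ref{lem:closure}.
\end{proof}

\begin{remark}
Part (2) fails for truncations. In an isometric copy of $(\{0,1,2,3\},\min\{|s-t|,2\})$ inside a Hadamard space, the three unit segments would form a local geodesic. It would then be a geodesic, and its endpoints would be at distance $3$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:isometric}]
By \cite{ANN}, the square root of every finite metric embeds with distortion arbitrarily close to $1$ into the quadratic Wasserstein space over $\R^3$, which has nonnegative curvature. Lemma~\ref{lem:closure} therefore gives $d\in\mathcal P_+(Y)$, and Theorem~\ref{thm:transform} gives $d\in\mathcal P_-(Y)$. Definition~\ref{def:conc} is unaffected by replacing $d$ with $\sqrt d$. So the last assertion follows by taking $Y$ to be the space of Theorem~\ref{thm:hadamard}.
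\end{proof}

\section{Hadamard expanders and entropy}

\subsection{The zigzag iteration}

Let $\gamma_+(G)$ be defined like $\gamma(G)$, but with $d(f(u),g(v))$ in place of $d(f(u),f(v))$ on both sides, for arbitrary pairs of maps $f,g$. The Ces\`aro average $\mathcal A_t(G)$ of a $d$-regular graph is the $td^{t-1}$-regular graph whose normalized adjacency matrix is the average of the powers $0,\dots,t-1$ of that of $G$.

We use two known facts from \cite{MN13,MN14,MN15}, in the form given in the subsection on zigzag expanders in Part~2 of \cite{EMN25}. There is a universal constant $K\ge1$ such that:
\begin{enumerate}
\item[(Z1)] $\gamma_+(\mathcal A_t(G))\le K\max\{1,\gamma_+(G)/t\}$ for every regular graph $G$ and every $t$.
\item[(Z2)] A Hadamard expander exists if some $d_0$-regular graph $G_0$ with $N$ vertices and $d_0\ge3$ satisfies $2K\gamma_+(G_0)^2\le\lfloor\log N/(3\log d_0)\rfloor$.
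\end{enumerate}

\begin{lemma}\label{lem:zigzag}
There is a universal $c>0$ with the following property. If some $d$-regular graph $G$ with $N\ge2$ vertices and $d\ge2$ has $\gamma(G)<c\log N/\log d$, then a Hadamard expander exists.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(G)$. Real valued functions show that $\gamma\ge1/2$. Let $G'$ be $G$ with $d$ loops added at each vertex. Given $f$ and $g$, let $a$ be the average of $d(f(u),g(v))^2$ over the edges of $G$, and let $b=\E_v\,d(f(v),g(v))^2$. Then
\[
\E_{u,v}\,d(f(u),g(v))^2\le2\,\E_{u,v}\,d(f(u),f(v))^2+2b\le2\gamma(2a+2b)+2b .
\]
Hence $\gamma_+(G')\le8\gamma+4$. Take $t=\lceil8\gamma+4\rceil\le18\gamma$. By (Z1), the graph $G_0=\mathcal A_t(G')$ has $\gamma_+(G_0)\le K$. Its degree is $t(2d)^{t-1}\le d^{3t}\le d^{54\gamma}$. So (Z2) applies with $c=1/(162(2K^3+1))$.
\end{proof}

\subsection{Amplification}

All finite sets carry the uniform probability measure. For a map $f$ from a finite set $V$ to a Hadamard space $Y$, and a partition $F$ of $V$, put
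\[
\Var(f)=\min_{y\in Y}\E\,d(f,y)^2,\qquad\Var(f|F)=\sum_{A\in F}\frac{|A|}{|V|}\Var(f|_A).
\]
Note that $\Var(f|F)\le\Var(f)\le\E_{u,v}\,d(f(u),f(v))^2\le4\Var(f)$.

\begin{definition}
A \emph{block system} with exponents $\alpha_1,\dots,\alpha_k\in[0,1]$ consists of finite sets $V_m$ and partitions $F_{m,1},\dots,F_{m,k}$ of $V_m$, defined for all large $m$. We require that $m^{-1}\log|V_m|$ have a finite positive limit, and that all blocks of $F_{m,i}$ have size at most $|V_m|^{\alpha_i+o(1)}$.
\end{definition}

Consider an inequality $\Var(f)\le\sum_iw_i\Var(f|F_{m,i})$. If it held with entropies in place of variances, then testing it on a point mass would force $\sum_iw_i\alpha_i\ge1$. This is the entropy bound. For a product set with the partitions into coordinate lines, Lemma~\ref{lem:orth} below attains it.

\begin{proposition}\label{prop:amplify}
Consider a block system, and let $\e,W>0$. Suppose that for all large $m$ there are weights $w_{m,i}\in[0,W]$ with $\sum_iw_{m,i}\alpha_i\le1-\e$ such that every Hadamard valued map $f$ on $V_m$ satisfies
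\begin{equation}\label{eq:block}
\Var(f)\le\sum_{i=1}^kw_{m,i}\Var(f|F_{m,i}).
\end{equation}
Then a Hadamard expander exists.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} The indices with $\alpha_i=1$ have total weight $w'\le1-\e$. Bound their terms by $\Var(f)$, move them to the left side of \eqref{eq:block}, and divide by $1-w'$. This preserves the hypotheses, with $W/\e$ in place of $W$. So we may assume that all $\alpha_i<1$.

Since the weights are bounded, we can choose $\beta_i\in(\alpha_i,1)$ close to $\alpha_i$, and then $p\in(0,1)$ close to $1$, so that for all large $m$,
\begin{equation}\label{eq:p}
\sum_iw_{m,i}\beta_i^p\le1 .
\end{equation}
Put $\beta=\min_i\beta_i$.

\smallskip\emph{Step 2: sparse Poincar\'e inequalities.} Let $\rho(B,\Delta)$ be the infimum of those $r$ for which there is a symmetric nonnegative $B\times B$ matrix $a$ with the following properties. Each row has sum at most $r$ and has at most $\Delta$ nonzero entries, and every Hadamard valued $f$ on $\{1,\dots,B\}$ satisfies
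\[
\Var(f)\le\frac1B\sum_{u,v}a_{uv}\,d(f(u),f(v))^2 .
\]
The function $\rho$ is nonincreasing in $\Delta$. It has three further properties.

First, $\rho(B,\Delta)\le1$ if $B\le\Delta$, as the constant matrix $1/B$ shows.

Second, let $B'\ge B$ and $q=\lfloor B'/B\rfloor$. Then
\begin{equation}\label{eq:cover}
\rho\big(B,(q+1)\Delta\big)\le(1+1/q)\,\rho(B',\Delta).
\end{equation}
To see this, choose $\pi:\{1,\dots,B'\}\to\{1,\dots,B\}$ with fibers of size $q$ or $q+1$. Then $\Var(f\circ\pi)\ge(qB/B')\Var(f)$. Given a matrix $a'$ for $B'$, take $a_{uv}=q^{-1}\sum_{\pi u'=u,\ \pi v'=v}a'_{u'v'}$.

Third, placing a matrix on each block and summing with the weights in \eqref{eq:block} gives
\begin{equation}\label{eq:compose}
\rho\big(|V_m|,k\Delta\big)\le\sum_iw_{m,i}\max_{A\in F_{m,i}}\rho\big(|A|,\Delta\big).
\end{equation}

\smallskip\emph{Step 3: recursion.} We claim that for every $s\ge\beta$ and $\eta>0$, all sufficiently large integers $t$ satisfy
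\begin{equation}\label{eq:claim}
\max_{B\le e^{st}}\rho\big(B,e^{(1+\eta)t}\big)\le(1+\eta)(s/\beta)^p .
\end{equation}
The first property handles all $B\le e^t$, and in particular proves the claim for $s\le1$. Since $\max_i\beta_i<1$, it suffices by induction to prove the claim for $s>1$, assuming it for each $\beta_is$.

Let $e^t<B\le e^{st}$, and let $m$ be the least index with $|V_m|\ge tB$. Then $\log|V_m|=\log B+o(t)$, uniformly in $B$. So $q=\lfloor|V_m|/B\rfloor$ satisfies $t\le q\le e^{o(t)}$, and for large $t$ the blocks of $F_{m,i}$ have size at most $e^{\beta_ist}$. By \eqref{eq:cover}, \eqref{eq:compose} and the inductive hypothesis with $\eta/2$,
\[
\rho\big(B,(q+1)k\,e^{(1+\eta/2)t}\big)\le\Big(1+\frac1t\Big)\Big(1+\frac\eta2\Big)\sum_iw_{m,i}\Big(\frac{\beta_is}\beta\Big)^p .
\]
Together with \eqref{eq:p}, this gives \eqref{eq:claim} for large $t$.

\smallskip\emph{Step 4: rounding.} Apply \eqref{eq:claim} with $\eta=1$. We obtain a matrix $a$ with parameters $B=\lfloor e^{st}\rfloor$, $\Delta=\lfloor e^{2t}\rfloor$ and $r=3(s/\beta)^p$. Join $u$ to $v$ by $\lceil\Delta a_{uv}/r\rceil$ edges. All degrees are at most $2\Delta$, so we may add loops to obtain a $2\Delta$-regular graph $G$.

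The average of $d(f(u),f(v))^2$ over the edges of $G$ is at least $\Var(f)/(2r)$. Hence $\gamma(G)\le8r$, and
\[
\frac{\gamma(G)\log(2\Delta)}{\log B}=O\big(\beta^{-p}s^{p-1}\big).
\]
For large $s$, Lemma~\ref{lem:zigzag} applies.
\end{proof}

By duality, if there is no Hadamard expander then the entropy bound is realized by actual maps.

\begin{corollary}\label{cor:model}
Suppose that no Hadamard expander exists. For every block system there are Hadamard valued maps $f_m$ on $V_m$, defined along a subsequence, such that $\Var(f_m)=1$ and $\Var(f_m|F_{m,i})\le\alpha_i+o(1)$ for all $i$.
\end{corollary}

\begin{proof}
Let $C_m\subset\R^k$ be the set of vectors $(\Var(f|F_{m,i}))_i$, where $f$ ranges over Hadamard valued maps with $\Var(f)=1$. Variances add under $\ell_2$ products, so $C_m$ is convex.

If the conclusion fails, there is $\e>0$ such that $C_m$ is disjoint from $\{y:\ y_i\le\alpha_i+\e\text{ for all }i\}$ for all large $m$. Separating these sets gives a probability vector $\lambda=\lambda(m)$ with $\lambda\cdot y\ge\lambda\cdot\alpha+\e$ for all $y\in C_m$. The weights $w_{m,i}=\lambda_i/(\lambda\cdot\alpha+\e)$ are at most $1/\e$ and satisfy \eqref{eq:block}. Also $\sum_iw_{m,i}\alpha_i\le1/(1+\e)$. This contradicts Proposition~\ref{prop:amplify}.
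\end{proof}

\subsection{Conditional barycenters}

We recall some facts from \cite{Stu03}. The maps $V\to Y$ form a Hadamard space under the metric $d(f,g)^2=\E_v\,d(f(v),g(v))^2$. The maps that are constant on the blocks of a partition $F$ form a closed convex subset $L_F$. The nearest point projection $P_F$ onto $L_F$ replaces $f$ on each block by its barycenter there. It is $1$-Lipschitz, it satisfies $d(f,P_Ff)^2=\Var(f|F)$, and
\begin{equation}\label{eq:obtuse}
d(f,g)^2\ge d(f,P_Ff)^2+d(P_Ff,g)^2\qquad(g\in L_F).
\end{equation}
The barycenter is $1$-Lipschitz with respect to the Wasserstein distance $W_1$. Finally, any four points of a Hadamard space satisfy Reshetnyak's inequality
\begin{equation}\label{eq:resh}
d(x_1,x_3)^2+d(x_2,x_4)^2\le d(x_2,x_3)^2+d(x_4,x_1)^2+2\,d(x_1,x_2)\,d(x_3,x_4).
\end{equation}

Call two partitions \emph{transversal} if each block of one meets each block of the other in exactly one point. A partition $F$ with blocks of equal size has a transversal $F^\perp$: number the points of each block, and group together the points that have the same number.

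\begin{lemma}\label{lem:orth}
If $F$ and $F^\perp$ are transversal, then every Hadamard valued $f$ satisfies
\[
\Var(f)+\Big(\sqrt{\Var(f|F^\perp)}-\sqrt{\Var(P_Ff)}\Big)^2\le\Var(f|F^\perp)+\Var(f|F).
\]
\end{lemma}

\begin{proof}
Put $g=P_Ff$, $g'=P_{F^\perp}f$ and $z=P_{F^\perp}g$. By transversality, $g$ has the same distribution on every block of $F^\perp$. So $z$ is constant, and $d(g,z)^2=\Var(g)$. Write $a=d(f,g')$, $a'=d(g,z)$ and $b=d(f,g)$. Inequality \eqref{eq:resh} for the points $f,g',z,g$ gives
\[
d(f,z)^2+d(g',g)^2\le d(g',z)^2+b^2+2aa'.
\]
By \eqref{eq:obtuse}, $d(g,g')^2\ge a'^2+d(z,g')^2$. Therefore
\[
\Var(f)\le d(f,z)^2\le b^2+2aa'-a'^2=a^2+b^2-(a-a')^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dichotomy}}

Take $c$ from Lemma~\ref{lem:zigzag}. Alternative (I) contradicts the first assertion of (II). Suppose now that (I) fails. Lemma~\ref{lem:zigzag} gives that first assertion, so it remains to prove \eqref{eq:entropy}.

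Write $Z=(Z_1,\dots,Z_k)$, and use natural logarithms. By continuity of entropy and Lemma~\ref{lem:closure}, we may assume that the law of $Z$ has rational probabilities with a common denominator $D$. We may also assume that $H(Z)>0$.

\smallskip\emph{Step 1: a block system.} For $n=Dm$, let $V_m$ be the set of sequences of $n$ values of $Z$ whose empirical distribution is the law of $Z$. Let $F_i$ partition $V_m$ according to the sequence of $i$th coordinates, and let $F_{ij}$ be the common refinement of $F_i$ and $F_j$. Permutations of the $n$ positions act transitively on $V_m$, so each of these partitions has blocks of equal size.

For a sequence of partitions $F$, let $h(F)$ be the limit of $n^{-1}\log(\text{number of blocks of }F)$. Stirling's formula gives $n^{-1}\log|V_m|\to H(Z)$, as well as $h(F_i)=H(Z_i)$ and $h(F_{ij})=H(Z_i,Z_j)$.

Fix an ordered pair $(i,j)$ with $H(Z_i|Z_j)>0$. We construct a coarsening $Q=Q_{ij}$ of $F_i$ that is almost independent of $F_j$. Given the $F_j$-block of a random point, its $F_i$-block is uniform over $L=e^{nH(Z_i|Z_j)+o(n)}$ possibilities. The number of blocks of $F_i$ divides $n!$, so its prime factors are at most $n$. For large $n$ it therefore has a divisor $M$ with
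\[
Le^{-\sqrt n}/n\le M\le Le^{-\sqrt n}.
\]
Divide the blocks of $F_i$ uniformly at random into $M$ classes of equal size. Fix a class and a block of $F_j$. The number of the $L$ possibilities that lie in this class is hypergeometric with mean $L/M\ge e^{\sqrt n}$. The Chernoff bound is valid for sampling without replacement \cite{Hoe}. By that bound, the relative deviation from the mean exceeds $1/n$ with probability at most $2\exp(-e^{\sqrt n}/(3n^2))$.

There are only $e^{O(n)}$ such events, so some division avoids all of them. It defines a partition $Q$ of $V_m$ into blocks of equal size, with $h(Q)=H(Z_i|Z_j)$, such that
\begin{equation}\label{eq:indep}
\Big|\frac{\Pr(A\cap A')}{\Pr(A)\Pr(A')}-1\Big|\le\frac1n\qquad(A\in Q,\ A'\in F_j).
\end{equation}
Let $Q'=Q'_{ij}$ be a coarsening of $F_i$ that is transversal to $Q$ when both are viewed as partitions of the set of blocks of $F_i$. Then $h(Q')=h(F_i)-h(Q)$.

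Let $\mathcal F$ consist of all the partitions $F_i$, $F_{ij}$, $Q_{ij}$ and $Q'_{ij}$. For each $F\in\mathcal F$ choose a transversal $F^\perp$ in $V_m$, so that $h(F^\perp)=H(Z)-h(F)$. Together these partitions form a block system, in which a partition $F$ has exponent $1-h(F)/H(Z)$.

\smallskip\emph{Step 2: variances equal entropies.} Apply Corollary~\ref{cor:model} and rescale. Along a subsequence we obtain maps $f$ with $\Var(f)=H(Z)$ such that, for all $F\in\mathcal F$,
\[
\Var(f|F)\le H(Z)-h(F)+o(1),\qquad\Var(f|F^\perp)\le h(F)+o(1).
\]
The two upper bounds add up to $\Var(f)+o(1)$. By Lemma~\ref{lem:orth}, both are equalities up to $o(1)$, and the square in that lemma tends to $0$. Writing $v_F=P_Ff$, we get
\begin{equation}\label{eq:exact}
\Var(f|F)=H(Z)-h(F)+o(1),\qquad\Var(v_F)=h(F)+o(1).
\end{equation}
If $F,F'\in\mathcal F$ and $F'$ is coarser than $F$, then $v_{F'}\in L_F$. So \eqref{eq:obtuse} and \eqref{eq:exact} give
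\begin{equation}\label{eq:nested}
d(v_F,v_{F'})^2\le\Var(f|F')-\Var(f|F)=h(F)-h(F')+o(1).
\end{equation}

\smallskip\emph{Step 3: the upper bound.} Put $p_i=v_{F_i}$. The triangle inequality through $v_{F_{ij}}$, together with \eqref{eq:nested}, gives
\[
d(p_i,p_j)\le\sqrt{H(Z_j|Z_i)}+\sqrt{H(Z_i|Z_j)}+o(1).
\]

\smallskip\emph{Step 4: the lower bound.} Suppose that $H(Z_i|Z_j)>0$, and let $Q,Q'$ be as in Step 1. Regard $p_i$ as a map on the set of blocks of $F_i$, where $Q$ and $Q'$ are transversal. By \eqref{eq:nested},
\[
\Var(p_i|Q)\le d(p_i,v_Q)^2\le h(F_i)-h(Q)+o(1),\qquad\Var(p_i|Q')\le d(p_i,v_{Q'})^2\le h(Q)+o(1).
\]
By \eqref{eq:exact}, these bounds add up to $\Var(p_i)+o(1)$. A second application of Lemma~\ref{lem:orth} therefore yields
\[
\Var(P_Qp_i)=h(Q)+o(1)=H(Z_i|Z_j)+o(1).
\]

On the other hand, $P_Qp_j$ is almost constant. Let $\nu$ be the distribution of $p_j$ and let $b$ be its barycenter. By \eqref{eq:indep}, the distribution $\nu_A$ of $p_j$ on a block $A\in Q$ satisfies $|\nu_A-\nu|\le\nu/n$. Hence
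\[
W_1(\nu_A,\nu)\le\int d(y,b)\,d|\nu_A-\nu|(y)\le\frac1n\sqrt{\Var(p_j)}=o(1).
\]
So $P_Qp_j$ is within $o(1)$ of the constant map $b$. Since $P_Q$ is $1$-Lipschitz,
\[
d(p_i,p_j)\ge d(P_Qp_i,P_Qp_j)\ge\sqrt{\Var(P_Qp_i)}-o(1)=\sqrt{H(Z_i|Z_j)}-o(1).
\]

The squared distance matrices of the points $p_1,\dots,p_k$ are bounded, so they converge along a further subsequence. By Lemma~\ref{lem:closure}, the limit is realized in a Hadamard space. It satisfies \eqref{eq:entropy} by Steps 3 and 4. \qed

\end{document}
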